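\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bC}{\boldsymbol{C}}
\DeclareMathOperator{\vbl}{vbl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Main}{Main}
\DeclareMathOperator{\Propose}{Propose}

\title[The sampling local lemma in linear time and in parallel]{The sampling Lov\'asz Local Lemma in linear time and polylogarithmic depth}
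\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an exact sampler for satisfying assignments in the Lov\'asz local lemma regime which runs in linear time and can be parallelized. Let $p$ be the largest violation probability, $\Delta$ the dependency degree, and $k$ the width of the constraints.
\begin{itemize}
\item If $6p\Delta^2\le 1$, the expected running time is linear in the size of the instance. For atomic constraints, the sampler can also be run in parallel time $k\Delta^6\log^{O(1)}n$. The exponent $2$ in the hypothesis is optimal. As far as we know, parallel samplers were previously available only far below this threshold.
\item For atomic constraints of width $k$ over an alphabet of size $q$, it suffices for sequential sampling that every variable--value pair occur in at most $q^{\lceil k/2\rceil}/100$ constraints. This is optimal up to an absolute constant for all $k,q\ge2$, and the expected running time is linear for fixed $q$. The result applies to $k$-CNF formulas and to hypergraph colorings.
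\end{itemize}
The sampler is a resampling algorithm whose bias is cancelled by occasionally running a random log backwards. The main point of the analysis is that the log with which it finishes is independent of its output.
\end{abstract}

\maketitle

\section{Introduction}

Consider $n$ independent random variables with finite ranges and a family $\mc C$ of $m\geq 1$ constraints. Each constraint $C$ depends on a nonempty set $\vbl(C)$ of at most $k$ variables, and we identify $C$ with the event that it is violated. Put
\[
p=\max_{C\in\mc C}\PP[C],\qquad \Delta=\max_{C\in\mc C}\#\{C'\in\mc C:\vbl(C)\cap\vbl(C')\neq\emptyset\}.
\]
By the Lov\'asz Local Lemma (LLL) \cite{EL}, a satisfying assignment exists if $ep\Delta\le1$. Moser and Tardos \cite{MT} showed how to find one with a linear expected number of resamplings and, given a little slack, in polylogarithmic parallel time.

The sampling LLL asks for a sample from $\mu$, the product measure $\PP$ conditioned on satisfying every constraint. This is harder than finding one solution: by work of Bez\'akov\'a et al.~\cite{BGGGS}, it is intractable when $p\Delta^2$ exceeds a constant, unless $\mathbf{NP}=\mathbf{RP}$.

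Following Moitra \cite{Moitra}, fast samplers based on projected Markov chains were developed in \cite{FGYZ,FHY}. Our starting point is the work of Jain, Pham, and Vuong \cite{JPV} on \emph{atomic} constraints, that is, constraints which forbid a single assignment. They sample within total variation distance $\epsilon$ in time $\tilde O(n((n/\epsilon)^\eta+\Delta)\Delta k)$, for any fixed $\eta>0$. Their hypothesis is $\Delta\lesssim q^{(k-1)/3}$ for large alphabets of size $q$, $\Delta\lesssim2^{0.1742k}$ for $k$-CNF formulas, and $p\Delta^{7.043}\lesssim1$ in general. He, Sun, and Wu \cite{HSW} then gave an exact sampler, He, Wang, and Yin \cite{HWY} treated arbitrary constraints with $p\Delta^5\lesssim1$, and Wang and Yin \cite{WY} reached $p\Delta^{2+o_q(1)}\lesssim1$ in the atomic case.

The work closest to ours is that of Liu, Wang, Yin, Zhang, and Zhou \cite{LWYZZ}, who obtained the optimal exponent. For arbitrary constraints with $4ep\Delta^2\le1$, they sample exactly using $O(m)$ expected constraint evaluations and $\tilde O(n+km\Delta^2)$ expected time. Achlioptas \cite{Ach} and Jain, Mizgerd, and Pham \cite{JMP} gave approximate samplers at the same scale, also under asymmetric hypotheses. All three algorithms process the constraints one after another. For parallel sampling, the result known to us is that of Liu and Yin \cite{LY}. It is based on the chain of \cite{FGYZ} for $k$-CNF formulas, whose range is $\Delta\lesssim2^{k/20}$.

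\subsection{Our results}
We first consider the setting of the main theorem of \cite{JPV}.

\begin{definition}
In an \emph{atomic $(k,\Delta,q)$-CSP}, every variable is uniform on $[q]$, and every constraint $C$ has exactly $k$ variables and forbids one assignment $\bC$ to them. The \emph{literal degree} $d$ is the maximum, over variables $v$ and values $a$, of the number of constraints $C$ with $v\in\vbl(C)$ and $\bC(v)=a$.
\end{definition}

Thus $d\le\Delta\le kqd$.

\begin{theorem}\label{thm:atomic}
Let $k,q\ge2$ and $\epsilon\in(0,1/2)$. An exactly uniform satisfying assignment of an atomic $(k,\Delta,q)$-CSP can be generated with the following guarantees.
\begin{enumerate}[(T1)]
\item If $\Delta\le q^{k/2}/\sqrt6$, then with probability at least $1-\epsilon$ the sequential time is
\[O(n+km+k\Delta^2\log(1/\epsilon)),\]
and the parallel time on $n+m$ processors is $k\Delta^6\log^{O(1)}(nm/\epsilon)$.
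\item If $d\le q^{\lceil k/2\rceil}/100$, then the expected sequential time is $O(n+kqm)$.
\end{enumerate}
All implied constants are absolute.
\end{theorem}

\begin{remark}
For every $k$ and $q$, the hypothesis of (T2) is optimal up to a factor of $400$, by the reduction of \cite{BGGGS}. Let $k=2t$ and take a graph of maximum degree $d=4q^t$. Give each vertex $t$ variables, call it occupied if they all equal $1$, and forbid adjacent occupied vertices. The occupied set then follows the hard-core model with fugacity
\[\frac1{q^t-1}>\frac4{d-2}\ge\frac{(d-1)^{d-1}}{(d-2)^d}.\]
Above the last quantity, approximate counting, and hence approximate sampling, is impossible in polynomial time unless $\mathbf{NP}=\mathbf{RP}$ \cite{SS}. These instances have $p\Delta^2\le64$, so (T1) is also optimal up to a constant for even $k$. For $k=2t+1$, give each constraint a new private variable and replace the constraint by its $q$ extensions. The literal degree becomes $4q^{t+1}$.
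\end{remark}

Applying (T2) with one constraint for each edge and each color gives the following.

\begin{corollary}
Let $k\ge2$, and let $(V,E)$ be a $k$-uniform hypergraph in which every vertex lies in at most $q^{\lceil k/2\rceil}/100$ edges. A uniform proper $q$-coloring can be generated in expected time $O(|V|+kq^2|E|)$.
\end{corollary}

\begin{corollary}
Let $k\ge2$. If every literal of a $k$-CNF formula occurs in at most $2^{\lceil k/2\rceil}/100$ clauses, a uniform satisfying assignment can be generated in expected time $O(n+km)$.
\end{corollary}

\begin{remark}
In terms of vertex and variable degrees, the condition of \cite{LWYZZ} allows degrees of order $q^{(k-1)/2}/k$ and $2^{k/2}/k$, respectively. Hardness is known from degree $5q^{k/2}$ for colorings with even $k,q\ge4$ \cite{GGW}, and from degree $5\cdot2^{k/2}$ for formulas \cite{BGGGS}.
\end{remark}

We now turn to general instances. Call a constraint $C$ \emph{explicit} if $\PP[C]$ is known and its variables can be drawn from $\PP[\,\cdot\mid C]$ in time $O(k)$. The constraints of an atomic $(k,\Delta,q)$-CSP are explicit, so the next theorem contains (T1).

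\begin{theorem}\label{thm:general}
Suppose that $6p\Delta^2\le1$, and let $\epsilon\in(0,1/2)$. There is an algorithm whose output has law exactly $\mu$ and which has the following properties.
\begin{enumerate}[(1)]
\item Its expected running time is $O(n+km)$.
\item If the constraints are explicit, its running time is $O(n+km+k\Delta^2\log(1/\epsilon))$ with probability at least $1-\epsilon$.
\item If the constraints are explicit, it can be simulated exactly on $n+m$ processors, in parallel time $k\Delta^6\log^{O(1)}(nm/\epsilon)$ with probability at least $1-\epsilon$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) improves the constant of \cite{LWYZZ} from $4e$ to $6$ and removes the factor $\Delta^2$ from their running time. Stopping the algorithm at the time in (2) gives an $\epsilon$-approximate sampler with a worst-case guarantee, without the factor $(n/\epsilon)^\eta$ of \cite{JPV}. Part (3) is a sampling analogue of the parallel Moser--Tardos theorem.

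Our results fall short in three respects. We do not claim that the constants $6$ and $100$ are sharp. The parallel time is polylogarithmic only when $k$ and $\Delta$ are. Finally, we prove no parallel bound under the hypothesis of (T2).
\end{remark}

\subsection{Techniques}
As in \cite{WY,LWYZZ,Ach,JMP}, we add one constraint at a time and repair the current sample. We write the old measure as a signed sum of multiples of the new one, up to local resampling. The terms are the leaves of a tree, and a token carrying the assignment moves down through positive nodes and up through negative ones.

Several ingredients have precedents. The cancellation is a probabilistic form of the Garsia--Milne involution principle \cite{GM}. The tree for Theorem~\ref{thm:general} is built from the $2$-tree expansion of \cite{LWYZZ}, whose sampler also balances even terms against odd terms. Signed flows are used in \cite{Ach,JMP}, recorded values are used to undo a resampling in \cite{JMP}, and our bound on the visits of the token is the occupation argument found in \cite{Ach}.

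The feature that we exploit is that our token turns around at most once, and that the leaf where it stops is independent of its output. This gives the exponential tail in Theorem~\ref{thm:general}. It also lets us prove that a typical assignment has no location which many different repairs would inspect (Lemma~\ref{lem:congestion}). A fixed-point iteration of the kind used in \cite{LY} then converges quickly, although no worst-case bound on influences is available.

For (T2) we use a different tree. Constraints which are more than half exposed are tested one variable at a time. The cost of these tests is paid for by the chance that such a constraint turns out to be violated, in which case the term vanishes.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:trees} introduces admissible repair trees and begins the proof that they exist (Proposition~\ref{prop:trees}). Section~\ref{sec:alg} presents the sampler and proves the first two parts of Theorem~\ref{thm:general}, and Section~\ref{sec:parallel} proves the third. Section~\ref{sec:finish} completes Proposition~\ref{prop:trees} and proves (T2).

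\section{Preliminaries}\label{sec:prelim}

We assume that every value of every variable has positive probability. A partial assignment $\sigma$ is identified with the event that the variables agree with it. For $S\subseteq\mc C$, let $G_S(X)$ be the indicator that the assignment $X$ satisfies all constraints in $S$, and put
\[Z_S=\sum_XG_S(X)\PP[X],\qquad \mu_S(X)=G_S(X)\PP[X]/Z_S.\]
Two constraints are adjacent if they share a variable. We write $B(C)$ for the set of constraints at distance at most two from $C$, including $C$. Thus $|B(C)|\le\Delta^2$.

Arithmetic operations, random choices and draws of a variable have unit cost, and evaluating a constraint costs $O(k)$. (The running times in \cite{LWYZZ} count bit operations.) Parallel bounds refer to a concurrent-read PRAM. The lists of constraints containing each variable are computed once, in time $O(n+km)$. For constraints which are not explicit, we use the following result.

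\begin{theorem}[Huber \cite{Huber}]\label{thm:huber}
Let $K>1$ and $\delta\in(0,1)$. Given independent coins of unknown bias $x\le(1-\delta)/K$, one can generate a coin of bias $Kx$ with $O(K/\delta)$ expected flips and operations.
\end{theorem}

\section{Repair trees}\label{sec:trees}

\subsection{Nodes and operations}
Fix $S_0\subsetneq\mc C$ and $A\in\mc C\setminus S_0$, and let $S^*=S_0\cup\{A\}$. A \emph{node} $u$ carries a weight $w(u)>0$, a sign, and a label $(S,\sigma)$. Here $S\subseteq S^*$ is the set of \emph{enforced} constraints, and $\sigma$ is an assignment to a set $U$ of \emph{exposed} variables. The constraints in $S^*\setminus S$ are \emph{waiting}. The node represents the measure
\[\nu_u(X)=w(u)\,G_S(X)\,\PP[X\mid\sigma],\]
whose total mass $\|\nu_u\|$ is at most $w(u)$. A node with label $(S^*,\emptyset)$ is \emph{terminal}. Distinct nodes may have the same label.

An \emph{operation} at $u$ gives it finitely many children. The \emph{outputs} of $u$ are its children of the same sign. Its \emph{inputs} are $u$ itself and its children of the opposite sign. We regard a family $(\nu_i)$ as a measure on pairs $(i,X)$. An operation must come with two randomized maps on such pairs: a \emph{forward move}, which sends the measure of the inputs to that of the outputs, and a \emph{backward move}, which sends the measure of the outputs to that of the inputs. In particular,
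\begin{equation}\label{eq:mass}
\sgn(u)\|\nu_u\|=\sum_{u'\text{ child of }u}\sgn(u')\|\nu_{u'}\|.
\end{equation}
We use three operations now, and a fourth in Section~\ref{sec:finish}. Write $w=w(u)$. Children have the sign of $u$ unless stated otherwise.

\begin{enumerate}[(O1)]
\item \emph{Insert} a waiting constraint $C$. This requires $U=\emptyset$. The \emph{main child} is $(S\cup\{C\},\emptyset)$, of weight $w$. For each assignment $\xi$ to $\vbl(C)$ violating $C$, there is a \emph{hit child} $(S,\xi)$ of weight $w\PP[\xi]$.

The forward move goes to the main child if $X$ satisfies $C$, and otherwise to the hit child which agrees with $X$. The backward move goes to $u$.

\item \emph{Remove} an enforced constraint $C$. The main child is $(S\setminus\{C\},\sigma)$, of weight $w$. For each assignment $\xi$ to $\vbl(C)\setminus U$ such that $\sigma\cup\xi$ violates $C$, there is a hit child $(S\setminus\{C\},\sigma\cup\xi)$ of weight $w\PP[\xi]$ and of the opposite sign.

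The forward move goes to the main child. The backward move goes to $u$ if $X$ satisfies $C$, and otherwise to the hit child which agrees with $X$.

\item \emph{Forget} with a set $M\subseteq S$. This requires that no constraint of $S\setminus M$ meet $F=U\cup\bigcup_{C\in M}\vbl(C)$. For each assignment $\xi$ to $F\setminus U$ such that $\sigma\cup\xi$ satisfies $M$, there is a child $(S\setminus M,\emptyset)$ of weight $w\PP[\xi]$.

The forward move goes to the child indexed by $\xi=X|_{F\setminus U}$ and redraws $X|_F$ from $\PP$. The backward move overwrites $X|_F$ with $\sigma\cup\xi$ and goes to $u$.
\end{enumerate}

The moves in (O1) and (O2) leave $X$ unchanged. They transport the measures as required because $G_{S'}=G_{S'\cup\{C\}}+\one_CG_{S'}$ for every $S'$. The moves in (O3) do so because $G_M$ depends only on $X|_F$, while $G_{S\setminus M}$ does not depend on $X|_F$. We call a step to a hit child a \emph{hit on $C$}.

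A \emph{repair tree} for $(S_0,A)$ is a rooted tree in which every nonterminal node has an operation and terminal nodes have no children. Its root is positive, has weight $1$ and label $(S_0,\emptyset)$, and inserts $A$. The main child of the root is terminal, and we denote it by $o$.

\subsection{Admissible repair trees}

\begin{definition}
A repair tree is \emph{admissible} if its nodes have potentials $\Psi(u)\ge1/2$, and its non-root nodes have charges $\kappa(u)\ge0$, with the following properties.
\begin{enumerate}[({A}1)]
\item $\Psi=1$ at terminal nodes, and $\theta:=\Psi(\mathrm{root})-1\le1$.
\item For every nonterminal node $u$,
\[\sum_{u'\text{ child of }u}w(u')\Psi(u')e^{\kappa(u')}\le w(u)\Psi(u).\]
\item Every infinite path from the root has infinite total charge.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:trees}
Every pair $(S_0,A)$ has an admissible repair tree in each of the following cases.
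\begin{enumerate}[(1)]
\item $6p\Delta^2\le1$. Here $\theta=1/(2\Delta^2)$.
\item The instance satisfies the hypothesis of (T2). Here $\theta\le6p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove Case 1 here and Case 2 in Section~\ref{sec:finish}.

At a node $u$, let $M$ be the set of enforced constraints meeting $U$, define $F$ as in (O3), and let $M'$ be the set of constraints in $S\setminus M$ meeting $F$. If $U=\emptyset$ and $u$ is not terminal, insert a waiting constraint. If $M'\neq\emptyset$, remove a member of $M'$. If $U\ne\emptyset$ and $M'=\emptyset$, forget with $M$. To fix the choices, keep $M'$ and the waiting constraints in lists and always take the first entry.

Put $N_C(u)=2$ if $C\in M'$, put $N_C(u)=1$ if $C$ is waiting or lies in $M$, and put $N_C(u)=0$ otherwise. Let $N=\sum_CN_C$. Forgetting changes none of these numbers. When $C$ is inserted or removed, passing to the main child lowers $N_C$ by one and changes nothing else. A hit on $C$ does not raise $N_C$, raises $N_{C'}$ by at most two for $C'\in B(C)$, and changes nothing else. So a hit raises $N$ by at most $2\Delta^2-1$.

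Let $\Psi=(1+\theta)^N$. Give hit children charge $1/11$ and all other nodes charge $0$. Then (A1) holds, as does (A2) for forgetting. A constraint which is inserted or removed is disjoint from $U$, so its hit children have total weight at most $pw(u)$. For these operations, (A2) therefore follows from
\[\frac{1+pe^{1/11}(1+\theta)^{2\Delta^2}}{1+\theta}\le\frac{1+e^{12/11}\theta/3}{1+\theta}\le1.\]
Finally, a path with $h$ hits has at most $1+2\Delta^2h$ insertions and removals, and it forgets at most $h$ times. This gives (A3).
\end{proof}

\section{The main sampling algorithm}\label{sec:alg}

Suppose that an admissible repair tree is specified for each pair $(S_0,A)$. Only the nodes that the algorithm visits are constructed.

\medskip
\noindent$\boldsymbol{\Main}$: Order the constraints as $A_1,\dots,A_m$ and draw $X_0\sim\PP$. For $t=1,\dots,m$, let $X_t=\Add(\{A_1,\dots,A_{t-1}\},A_t,X_{t-1})$. Return $X_m$.

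\medskip
\noindent$\boldsymbol{\Propose}(S_0,A)$: From the root, go to each hit child $u'$ with probability $w(u')\Psi(u')$. From any other nonterminal node $u$, go to each child $u'$ with probability $w(u')\Psi(u')/(w(u)\Psi(u))$. Stop with the remaining probability, and stop at terminal nodes. Return the last node visited.

\medskip
\noindent$\boldsymbol{\Add}(S_0,A,X)$: Let $\ell^-=\Propose(S_0,A)$. Place a token carrying $X$ at the root, and move it as follows.
\begin{enumerate}[(R1)]
\item At a positive nonterminal node, make the forward move of that node.
\item At a negative node, make the forward move of its parent if the parent is positive, and the backward move of its parent if the parent is negative.
\item At $o$, if $\ell^-$ is a negative terminal node, jump to $\ell^-$ without changing the assignment. Otherwise halt.
\item At any other positive terminal node, halt.
\end{enumerate}
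Return the assignment carried by the token. We write $\ell^+$ for the node where it halts.

\medskip
Rule (R1) leads to a positive child, and (R2) leads to a negative parent or to a positive sibling. So after a jump, the token climbs part of the path to $\ell^-$, crosses to a positive node, and from then on descends. Apart from $o$, it visits only nodes on the paths from the root to $\ell^-$ and to $\ell^+$.

\begin{theorem}\label{thm:add}
Suppose that $Z_{S_0}>0$ and $X\sim\mu_{S_0}$. Then $Z_{S^*}>0$, and $\Add(S_0,A,X)$ halts almost surely. Its output has law $\mu_{S^*}$ and is independent of $\ell^+$. Moreover, for every terminal node $\ell\ne o$,
\begin{equation}\label{eq:dominate}
\Pr[\ell^+=\ell]\le w(\ell)=\Pr[\ell^-=\ell].
\end{equation}
\end{theorem}

\subsection{The weight of long paths}
Let $\kappa^*(u)$ be the total charge on the path from the root to $u$.

\begin{lemma}\label{lem:tail}
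The total weight of the nodes at depth $j$ tends to $0$ as $j\to\infty$. The procedure $\Propose$ stops almost surely, and $\Pr[\kappa^*(\ell^-)\ge x]\le\theta e^{-x}$ for every $x>0$.
\end{lemma}

\begin{proof}
Let $\mc U$ be a set of nodes which contains neither the root nor $o$, and in which no node is an ancestor of another. Since $w(o)\Psi(o)=1$, repeated use of (A2) gives
\[\sum_{u\in\mc U}w(u)\Psi(u)e^{\kappa^*(u)}\le\theta.\]
Also, $\Propose$ visits each $u\in\mc U$ with probability $w(u)\Psi(u)$. By (A3) and K\H{o}nig's lemma, the least value of $\kappa^*$ at depth $j$ tends to infinity. Taking for $\mc U$ the nodes at depth $j$, and using $\Psi\ge1/2$, gives the first two claims. For the last, take the nodes at which $\kappa^*$ first reaches $x$.
\end{proof}

\subsection{The distribution of the output}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
The equality in \eqref{eq:dominate} holds because $\Psi(\ell)=1$. Iterate \eqref{eq:mass} down to depth $j$ and let $j\to\infty$. By Lemma~\ref{lem:tail},
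\begin{equation}\label{eq:identity}
Z_{S_0}=Z_{S^*}\sum_{\ell\text{ terminal}}\sgn(\ell)w(\ell),
\end{equation}
and the series converges absolutely. In particular $Z_{S^*}>0$.

The token can visit $o$ only at its first step, and $\ell^-$ is independent of $X$. So the token is a Markov chain on pairs $(u,X)$. Let $\mathsf K$ be its substochastic kernel, and let $\nu=(\nu_u)_u$. We claim that
\begin{equation}\label{eq:balance}
\nu=\nu_{\mathrm{root}}+\nu\mathsf K.
\end{equation}
No move enters the root, and every other node is entered in just one way.
\begin{itemize}
\item A positive child of a positive node $u$ is entered by the forward move of $u$. All inputs of $u$ make this move.
\item A negative nonterminal node $u$ and its positive children are entered by the backward move of $u$. All outputs of $u$ make this move.
\item A negative terminal node $\ell$ is entered from $o$, with probability $w(\ell)$.
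\end{itemize}
In the first two cases, each node receives its own measure by the definition of the moves. In the third it receives $w(\ell)\nu_o=\nu_\ell$. This proves \eqref{eq:balance}.

The token starts with law $\nu_{\mathrm{root}}/Z_{S_0}$. By \eqref{eq:balance} and induction on $j$, we have $\sum_{i\le j}\nu_{\mathrm{root}}\mathsf K^i\le\nu$. Hence the expected number of visits to $(u,X)$ is at most $\nu_u(X)/Z_{S_0}$. In particular the token stays on the support of $\nu$, where its moves are defined. The probability that it reaches depth $j$ tends to $0$ by Lemma~\ref{lem:tail}, so it halts almost surely.

Let $\tilde w(o)$ be $1$ minus the total weight of the negative terminal nodes, and let $\tilde w=w$ at the other positive terminal nodes. The bound on visits gives
\[\Pr[\ell^+=\ell\text{ and the output is }Y]\le\frac{\tilde w(\ell)Z_{S^*}}{Z_{S_0}}\,\mu_{S^*}(Y).\]
Summed over $\ell$ and $Y$, the left side is $1$, and so is the right side by \eqref{eq:identity}. Thus equality holds throughout. This gives the law of the output and its independence from $\ell^+$. Since $Z_{S^*}\le Z_{S_0}$, it also gives \eqref{eq:dominate}.
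\end{proof}

By induction, $\Main$ returns an exact sample from $\mu$, for any order of the constraints. The same induction shows more.

\begin{corollary}\label{cor:indep}
Start from a sample of $\mu_S$ and add a fixed sequence of constraints. The halting nodes of the successive calls and the final assignment are mutually independent.
\end{corollary}

\subsection{Analysis of the running time}\label{sub:time}

\begin{proof}[Proof of Theorem~\ref{thm:general}(1) and (2)]
Use the tree from Case 1 of Proposition~\ref{prop:trees}. After a hit on $C$, we update $M$, $M'$ and $F$ by scanning the constraints which contain the variables newly added to $U$ or $F$. These constraints lie in $B(C)$ and each is met at most $2k$ times, so the update costs $O(k\Delta^2)$. A path with $h$ hits can therefore be traversed in time $O(k+k\Delta^2h)$. We record all changes on a stack, so that climbing a path costs no more than descending it.

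Consider $\Propose$ at a node $u$ which inserts or removes $C$. With probability $1/(1+\theta)$ it goes to the main child. Otherwise, we say that it makes an \emph{attempt at $C$}. At the root, it makes an attempt with probability $\theta$ and otherwise stops. All hit children $u'$ of $u$ have the same value of $N$. In an attempt, we compute
\[K=(1+\theta)^{N(u')-N(u)+1}/\theta\le2e\Delta^2.\]
With probability $K\PP[C]\le e/3$ we draw $\xi$ from $\PP[\,\cdot\mid C]$ and go to the corresponding hit child. Otherwise we stop. These are the prescribed transition probabilities. At a node which forgets, we draw $\xi$ from $\PP$ and stop if $\sigma\cup\xi$ violates $M$.

An attempt at an explicit constraint takes time $O(k\Delta^2)$. For a general constraint the same bound holds in expectation. Indeed, Theorem~\ref{thm:huber} gives a coin of bias $2e\Delta^2\PP[C]$ from $O(\Delta^2)$ expected evaluations, and we thin this coin to bias $K\PP[C]$. Finding $\xi$ by rejection takes $1/\PP[C]$ expected trials, and is needed only with probability $K\PP[C]$.

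In the $t$th call, let $a_t$ be the number of attempts, and let $h_t$ be the number of hits on the path to $\ell^+$. Apart from its attempts, the call costs $O(k+k\Delta^2(a_t+h_t))$. Every attempt but the last is a hit. So Lemma~\ref{lem:tail} and \eqref{eq:dominate} give
\begin{equation}\label{eq:tails}
\Pr[a_t>j]\le\theta e^{-j/11},\qquad\Pr[h_t>j]\le\theta e^{-j/11}\qquad(j=0,1,\dots).
\end{equation}
Since $\theta\Delta^2=1/2$, each call has expected cost $O(k)$. This proves (1).

By \eqref{eq:tails}, both $\EE e^{a_t/22}$ and $\EE e^{h_t/22}$ are $1+O(\theta)$. For a fixed order, the $a_t$ are independent because $\Propose$ does not read the assignment. The $h_t$ are independent by Corollary~\ref{cor:indep}. Applying the exponential Markov inequality to each family separately gives $\sum_t(a_t+h_t)=O(\theta m+\log(1/\epsilon))$ with probability at least $1-\epsilon$. This proves (2).
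\end{proof}

\section{Parallel simulation: proof of Theorem~\ref{thm:general}(3)}\label{sec:parallel}

We continue with the implementation in Section~\ref{sub:time}, for explicit constraints. Put
\[r=\lceil40\log_2(2m/\epsilon)\rceil,\qquad J=100r^2,\qquad L=J\Delta^2,\qquad\Lambda=40r^2L.\]

\subsection{Preliminaries}
Regard each constraint $C$ as a \emph{site}. Its \emph{content} is the restriction $X|_{\vbl(C)}$, together with a bit saying whether $C$ has been added. For a call $\Add(S,A,X)$, define two sets of sites:
\begin{itemize}
\item $Q_A$ is the union of $\{A\}$ and the balls $B(C)$ over all $C$ at which $\Propose$ makes an attempt;
\item $R_A$ is the union of $\{A\}$ and the balls $B(C)$ over all $C$ hit on the path to $\ell^+$.
\end{itemize}
Once its random seed is fixed, the call is a deterministic procedure which reads sites one at a time. By the construction of the tree, $\Propose$ reads only the bits of sites in $Q_A$, and the token reads only sites in $Q_A\cup R_A$. Every variable written belongs to a constraint at distance at most one from a hit. So every site which contains a written variable also lies in $Q_A\cup R_A$.

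A call is \emph{long} if it makes more than $J$ attempts or if the path to $\ell^+$ has more than $J$ hits. When $X\sim\mu_S$, this has probability at most $2e^{-J/11}$, by \eqref{eq:tails}. A call which is not long has $|Q_A|,|R_A|\le L$.

\begin{lemma}\label{lem:load}
Let $X\sim\mu_S$. For every site $z$,
\[\sum_{A\notin S}\Pr[z\in R_A]\le\sum_{A\notin S}\Pr[z\in Q_A]\le7.\]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:dominate}. For the second, let $\alpha(C)$ be the expected number of attempts at $C$, summed over all $A\notin S$. It is finite by \eqref{eq:tails}.

Recall how $N_C$ changes in the proof of Proposition~\ref{prop:trees}. On any path from the root, the number of nodes which insert or remove $C$ is at most $\one[C=A]$ plus twice the number of hits on members of $B(C)$. Each such node leads to an attempt with conditional probability at most $\theta$, and each attempt leads to a hit with conditional probability at most $e/3$. Therefore
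\[\alpha(C)\le\theta\Big(1+\frac{2e}3\sum_{C'\in B(C)}\alpha(C')\Big)\le\theta+\frac e3\max\alpha.\]
So $\max\alpha\le11\theta$, and the second sum in the statement is at most $1+\sum_{C\in B(z)}\alpha(C)\le7$.
\end{proof}

\subsection{Congestion at a typical assignment}
Lemma~\ref{lem:load} averages over $X$, whereas we need a bound conditional on $X$. Call $X$ \emph{good for $S$} if
\[\sum_{A\notin S}\Pr[z\in Q_A\cup R_A\mid X]\le\Lambda\qquad\text{for every site }z.\]

\begin{lemma}\label{lem:congestion}
An assignment $X\sim\mu_S$ is good for $S$ with probability at least $1-4m^32^{-r}$.
\end{lemma}

The calls for different $A$ share the assignment $X$, so they are dependent. The idea is that if many of them reach $z$ separately, then they must collide when run in succession. In a successive run, Corollary~\ref{cor:indep} applies.

\begin{proof}
Give the constraints $A\notin S$ independent seeds, and let $Q_A,R_A$ refer to the \emph{isolated} call $\Add(S,A,X)$. Fix $z$. We will show that
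\begin{equation}\label{eq:congestion}
\Pr\big[\#\{A:z\in Q_A\cup R_A\}>39r^2L\big]\le4m2^{-r}.
\end{equation}
This suffices. By Markov's inequality, the conditional probability of this event given $X$ is at most $1/m$, except with probability $4m^22^{-r}$. The conditional mean of the count is then at most $39r^2L+1\le\Lambda$, and we take a union bound over $z$.

For a sequence $(A_1,\dots,A_j)$ of distinct constraints outside $S$, start from $(S,X)$ and add them in succession, using the same seeds. Let $R'_1,\dots,R'_j$ be the sets $R$ of these calls. Call the sequence \emph{linked} if, for every $i$, we have $|R_i'|\le L$ and $R'_i$ meets $\{z\}\cup R'_1\cup\dots\cup R'_{i-1}$.

By Corollary~\ref{cor:indep}, conditionally on $R'_1,\dots,R'_j$, the current assignment has law $\mu_{S\cup\{A_1,\dots,A_j\}}$. So by Lemma~\ref{lem:load}, a linked sequence of length $j<r$ has at most $7rL$ linked one-term extensions in conditional expectation. Hence the expected number of linked sequences of length $j\le r$ is at most $(7rL)^j$.

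Consider the following events.
\begin{enumerate}[(E1)]
\item Every site lies in at most $r$ of the sets $Q_A$.
\item All sets $Q_A$ and $R_A$ have size at most $L$.
\item There are fewer than $(14rL)^r$ linked sequences of length $r$.
\item Every one-term extension of a linked sequence of length $j<r$ has $|R'_{j+1}|\le L$.
\end{enumerate}
The sets $Q_A$ are independent, so by Lemma~\ref{lem:load}, (E1) fails with probability at most $m7^r/r!\le m2^{-r}$. Event (E2) fails with probability at most $2me^{-J/11}\le2^{-r}$. Event (E3) fails with probability at most $2^{-r}$, by Markov's inequality. Event (E4) fails with probability at most $r(7rL)^rme^{-J/11}\le2^{-r}$, where we use $7rL\le700r^3m^2\le e^r$. So all four events hold with probability at least $1-4m2^{-r}$, and we assume that they do.

Let $\mc N=\{A:z\in R_A\}$. By (E1), it is enough for \eqref{eq:congestion} to show that $|\mc N|<38r^2L$. Suppose otherwise. For $A,A'\in\mc N$, possibly equal, draw an arc $A\to A'$ if $Q_A\cup R_A$ meets $Q_{A'}$. By (E1) and (E2), all out-degrees are at most $2rL$. So the set $\mc N'$ of vertices with in-degree at most $4rL$ has size at least $19r^2L$.

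We build linked sequences in $\mc N'$ one term at a time, keeping the property that each call makes the same proposal as its isolated version. Suppose that $A_1,\dots,A_j$ have been chosen, with $j<r$, and let $W=R'_1\cup\dots\cup R'_j$. At most $4r^2L$ members of $\mc N'$ have an arc to some $A_i$, and these include the $A_i$ themselves. By (E1), at most $r^2L$ members $A$ have $Q_A\cap W\ne\emptyset$. Let $A$ be any of the remaining members, of which there are at least $14r^2L$, and add it next.

The first $j$ calls have changed only sites in $W^+=W\cup Q_{A_1}\cup\dots\cup Q_{A_j}$. This set misses $Q_A$, so the new call makes the same proposal as its isolated version. The two calls continue to agree until they read a site of $W^+$.
\begin{itemize}
\item If they never do, then $R'_{j+1}=R_A$, which contains $z$.
\item Otherwise, let $z'$ be the first such site. Both calls read $z'$, and $z'\notin Q_A$, so $z'\in R_A\cap R'_{j+1}$. Since $A$ has no arc to any $A_i$, we must have $z'\in W$.
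\end{itemize}
In both cases the extended sequence is linked, by (E4). We obtain at least $(14r^2L)^r$ linked sequences of length $r$, contradicting (E3).
\end{proof}

\subsection{The fixed-point iteration}

\begin{proof}[Proof of Theorem~\ref{thm:general}(3)]
Choose a uniformly random order $A_1,\dots,A_m$, an assignment $X_0\sim\PP$, and an independent seed for each step. Put $S_t=\{A_1,\dots,A_t\}$. These choices determine a run $X_0,\dots,X_m$ of $\Main$, which we call the true run. Let $W_t$ be the list of the variables written in step $t$, with their values at the end of that step.

We compute guesses $W_t^s$ in rounds, starting from empty lists $W_t^0$. Let $X^s_t$ be the result of overwriting $X_0$ with $W_1^s,\dots,W_t^s$ in this order. In round $s$, processor $t$ runs $\Add(S_{t-1},A_t,X_{t-1}^{s-1})$ with the seed of step $t$, and lets $W_t^s$ be the resulting list. If the call becomes long or reaches an undefined move, the processor aborts it and takes the empty list.

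Let $s^*=24rL\Lambda$, and perform $s^*+1$ rounds. If the last round changes no list and aborts no call, then all lists are correct by induction on $t$, and we output $X_m^{s^*}=X_m$. Otherwise we compute the true run sequentially. In either case the output is $X_m$, which has law $\mu$.

Let $\mc G_t$ be the event that, for all $i\le t$, the assignment $X_{i-1}$ is good for $S_{i-1}$ and the true step $i$ is not long. By Lemma~\ref{lem:congestion},
\[\Pr[\mc G_m^c]\le4m^42^{-r}+2me^{-J/11}\le\epsilon/2.\]
Put $e_s(t)=\Pr[\mc G_t\text{ holds and }W^s_t\ne W_t]$.

Let $D$ be the set of sites on which $X_{t-1}^{s-1}$ and $X_{t-1}$ differ. A variable on which they differ appears in $W_i$ or $W_i^{s-1}$ for some $i<t$ with $W_i\neq W_i^{s-1}$. Hence, on $\mc G_{t-1}$,
\[|D|\le4L\cdot\#\{i<t:W_i^{s-1}\ne W_i\}.\]
On $\mc G_t$, we can have $W_t^s\ne W_t$ only if the true step $t$ reads a site of $D$.

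Condition on $X_0$ and on the constraints and seeds of the first $t-1$ steps. This determines $D$, $X_{t-1}$ and $\mc G_{t-1}$, and leaves $A_t$ uniform on $m-t+1$ constraints. If $X_{t-1}$ is good, the true step $t$ therefore reads a site of $D$ with conditional probability at most $\Lambda|D|/(m-t+1)$. It follows that
\[e_s(t)\le\frac{4L\Lambda}{m-t+1}\sum_{i<t}e_{s-1}(i).\]
We iterate this, using $e_0\le1$ and $\sum_t1/(m-t+1)\le r$, and obtain
\[\sum_te_s(t)\le m\sum_{t_1<\dots<t_s}\ \prod_{i=1}^s\frac{4L\Lambda}{m-t_i+1}\le m\frac{(4rL\Lambda)^s}{s!}.\]
For $s=s^*$ this is at most $m2^{-s^*}\le\epsilon/2$. So with probability at least $1-\epsilon$, the event $\mc G_m$ holds and all guesses in round $s^*$ are correct. The sequential fallback is then not used.

In one round, each processor performs $O(kL)$ operations, keeping its private changes in a search tree. Between rounds we sort the $O(mkL)$ writes by variable and step, so that each value of $X^{s-1}_{t-1}$ can be found by binary search. A round thus takes parallel time $kL\log^{O(1)}(nm/\epsilon)$, and the preprocessing and output take no longer. Since $L=O(r^2\Delta^2)$ and $s^*=O(r^7\Delta^4)$, the theorem follows.
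\end{proof}

\section{Finishing the proofs of Proposition~\ref{prop:trees} and Theorem~\ref{thm:atomic}}\label{sec:finish}

Assume the hypothesis of (T2), so that $p=q^{-k}$. Put $t=\lfloor k/2\rfloor$ and $\tau=q^{t-k}$. Since $k\le3t$ and $k2^{1-t}\le3$, we have
\begin{equation}\label{eq:params}
\tau\le d\tau\le0.01,\qquad dp\le0.01q^{-t},\qquad qdp\le0.01,\qquad kqdp\le0.03.
\end{equation}

At a node $(S,\sigma)$, let $j(C)=|\vbl(C)\cap U|$. An enforced constraint is \emph{touched} if $j(C)\ge1$. A touched constraint is \emph{dead} if $\sigma$ disagrees with $\bC$. Otherwise it is \emph{light} if $j(C)\le t$, and \emph{heavy} if $j(C)>t$. A heavy constraint has at most $t$ unexposed variables. If it has none, then the measure of the node is zero. We omit such nodes from the tree, together with children of weight zero.

\subsection{Testing a variable}
The fourth operation applies at a node $u$ of weight $w$ at which every touched constraint is heavy.

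Let $v\notin U$. Let $H$ be the set of heavy constraints containing $v$, and put
\[T=\{\bC(v):C\in H\},\qquad\rho=|T|/q,\qquad S'=S\setminus H.\]
Let $C_1,\dots,C_g$ be the constraints in $S'$ which contain $v$. None of them is touched. \emph{Testing $v$} gives $u$ the following children.
\begin{itemize}
\item For each $a\in T$, an \emph{exposure child} $(S,\sigma\cup\{v\mapsto a\})$ of weight $w/q$.
\item A main child $(S',\sigma)$ of weight $(1-\rho)w$.
\item For each $i$, a hit child $(S'\setminus\{C_i,\dots,C_g\},\sigma\cup\bC_i)$. If $\bC_i(v)\in T$, it has weight $(1-\rho)pw$. Otherwise it has weight $\rho pw$ and the opposite sign.
\end{itemize}

\emph{Forward move.} From $u$ with $X(v)\in T$, go to the exposure child for $X(v)$. From $u$ with $X(v)\notin T$, go to the main child with probability $1-\rho$. In all remaining cases, redraw $X(v)$ uniformly from $T$. Then go to the hit child of the first violated $C_i$, or to the main child if there is none.

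\emph{Backward move.} From an exposure child, or from the main child with $X(v)\notin T$, go to $u$. In all remaining cases, redraw $X(v)$ uniformly from $[q]\setminus T$. Then go to the hit child of the first violated $C_i$, or to $u$ if there is none.

To check these moves, let
\[\lambda(X)=w\,G_{S'\setminus\{C_1,\dots,C_g\}}(X)\,\PP[X\mid\sigma].\]
Under $\lambda$, the value $X(v)$ is uniform and independent of the other variables. Let $\lambda_i$ be the restriction of $\lambda$ to the event that $C_i$ is the first violated constraint among $C_1,\dots,C_g$, and let $\lambda_0$ be its restriction to the event that none is violated.

The part of $\nu_u$ with $X(v)\in T$ is the sum of the measures of the exposure children. The rest of $\nu_u$ is $\lambda_0\one[X(v)\notin T]$. The main child has measure $(1-\rho)\lambda_0$. The $i$th hit child has measure $(1-\rho)\lambda_i$ if $\bC_i(v)\in T$, and $\rho\lambda_i$ otherwise. So, after the parts moved without redrawing are matched, the remaining input and output measures add up to
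\[\rho\,\lambda\,\one[X(v)\notin T]\qquad\text{and}\qquad(1-\rho)\,\lambda\,\one[X(v)\in T],\]
respectively. Each is divided among the nodes according to the first violated $C_i$. The two redraws exchange these measures, as required.

\subsection{The potential}

\begin{proof}[Proof of Proposition~\ref{prop:trees}, Case 2]
At a nonterminal node, apply the first of the following rules which is available.
\begin{enumerate}[(i)]
\item If $U=\emptyset$, insert a waiting constraint.
\item Remove a dead or light constraint.
\item Choose a heavy constraint with the fewest unexposed variables, and test one of these variables.
\item Forget with $M=\emptyset$.
\end{enumerate}

Let $\gamma=q^{-t}/2$. Define $b_0=1$ and $b_f=b_{f-1}/q-\gamma$. For $1\le f\le t$ we have $0\le q^{-f}-2\gamma\le b_f\le1/2$, and $b_f$ decreases with $f$. Let $b(u)=b_f$, where $f$ is the least number of unexposed variables in a heavy constraint. If there is no heavy constraint, let $b(u)=0$.

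Next, let $\phi(1)=5qp$, and let $\phi(j)=5\tau j/t$ for $2\le j\le t$. Since $2^j/j$ is nondecreasing on the positive integers, $q^{j-t}\le j/t$ for $1\le j\le t$. Hence
\begin{equation}\label{eq:phi}
5q^{j-k}\le\phi(j)\le5\tau j/t\qquad(1\le j\le t).
\end{equation}
Let $N(u)$ now denote the number of waiting or touched constraints, and put
\[\Psi_0(u)=\exp\Big(5pN(u)+\sum_{C\text{ light}}\phi(j(C))\Big),\qquad\Psi(u)=(1-b(u))\Psi_0(u).\]
Give each hit child charge $1/11$, and give each child of a test an additional charge $\gamma/2$. Then $\Psi\ge1/2$, and (A1) holds with $\theta=e^{5p}-1\le6p$. A path with finitely many hits and tests is finite, which gives (A3). It remains to check (A2).

\medskip\noindent\emph{Hits.} A hit exposes at most $k$ new variables, so it raises $N$ by at most $kqd$. Suppose that a constraint gains $i\ge1$ exposed variables and is light afterwards. By \eqref{eq:phi} and the definition of $\phi$, its term grows by at most $5\tau(i+1)/t\le10\tau i/t$. Such a constraint agrees with the new values, so these numbers $i$ sum to at most $kd$. By \eqref{eq:params}, the exponent in $\Psi_0$ grows by at most $0.15+0.3$. Thus every hit child $u'$ of $u$ satisfies
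\begin{equation}\label{eq:hit}
e^{1/11}\Psi(u')\le1.75\,\Psi_0(u)\le3.5\,\Psi(u).
\end{equation}

\medskip\noindent\emph{Insertions, removals and forgetting.} When we forget or remove a dead constraint, there is one child, and it has the weight and potential of its parent. When we insert a constraint, put $x=p$. When we remove a light constraint $C$, put $x=q^{j(C)-k}$. In both cases the hit child has weight $xw(u)$, and by \eqref{eq:phi} the main child has potential at most $e^{-5x}\Psi(u)$. Since $x\le0.01$, we have $e^{-5x}+3.5x\le1$. Together with \eqref{eq:hit}, this gives (A2).

\medskip\noindent\emph{Tests.} We divide the terms of (A2) by $w(u)\Psi_0(u)$, and leave aside the charge $\gamma/2$ for the moment. For $a\in T$, let $f_a$ be the least number of unexposed variables in a constraint $C\in H$ with $\bC(v)=a$.

Exposing $v\mapsto a$ touches at most $qd$ new constraints. At most $d$ of them become light, each with $j=1$. So $\Psi_0$ grows by a factor of at most $e^{10qdp}\le1+11qdp$. The child has a heavy constraint with $f_a-1$ unexposed variables, and therefore contributes at most
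\[\frac{(1-b_{f_a-1})(1+11qdp)}q\le\frac1q-b_{f_a}-\gamma+11dp.\]
This includes the case $f_a=1$, in which the child is omitted and $1-b_0=0$.

The main child contributes at most $1-\rho$. The hit children have total weight at most $(|T|dp+qd\rho p)w(u)=2|T|dp\,w(u)$, so by \eqref{eq:hit} they contribute at most $4|T|dp$. By rule (iii), $b_{f_a}=b(u)$ for some $a\in T$. By \eqref{eq:params}, $15dp\le\gamma/2$. Hence the sum of all contributions is at most
\[1-\sum_{a\in T}b_{f_a}-|T|(\gamma-15dp)\le1-b(u)-\gamma/2\le e^{-\gamma/2}(1-b(u)).\]
This is (A2).
\end{proof}

\subsection{The running time}

\begin{proof}[Proof of Theorem~\ref{thm:atomic}]
Part (T1) is contained in Theorem~\ref{thm:general}. For (T2), the output of $\Main$ is uniform by Proposition~\ref{prop:trees} and Theorem~\ref{thm:add}. We show that each call has expected cost $O(kq)$.

Maintain the counts $j(C)$, lists of the waiting, dead and light constraints, and a list of heavy constraints for each value of $j$. A path with $h$ hits and $s$ tests makes at most $kh+s$ exposures of variables. Each exposure costs $O(qd)$, and accounts for $O(qd)$ later removals and insertions of cost $O(k)$ each. A move at a test costs $O(kqd)$. So the path can be traversed in either direction in time $O(k+kqd(kh+s))$.

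By Lemma~\ref{lem:tail} and \eqref{eq:dominate}, the paths to $\ell^-$ and $\ell^+$ each have expected charge at most $6p$. For each of them, $\EE h=O(p)$ and $\EE s=O(p/\gamma)=O(\tau)$. By \eqref{eq:params}, their expected cost is
\[O(k+k\cdot kqdp+kq\cdot d\tau)=O(kq).\]

Finally, $\Propose$ need not compute the potentials of all children. The verification of (A2) gives explicit upper bounds on its transition probabilities, whose sum at each node is at most $1$. We select a child according to these bounds, compute its potential, and accept it with the ratio of its true probability to the bound. If we reject it, we stop. A rejected child costs $O(kqd)$. It occurs at most once, and only if a child was selected at the root, which has probability $O(p)$. This adds $O(1)$ to the expected cost. Summing over the $m$ calls proves (T2).
\end{proof}

\end{document}
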